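\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\II}{\mathbb I}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\mm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Families with dense classical points]{The size of $p$-adic families with dense classical points for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

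Let $F$ be a totally real or an imaginary CM field, and let $p>n\geq 2$ be a prime that splits completely in $F$. To describe the results we take $F=\Q$, and put $m=\lfloor n/2\rfloor$. Let $X$ be the generic fibre of the deformation space, with fixed determinant and no condition at $p$, of a mod $p$ Galois representation which has large image and comes from an ordinary cusp form for $\GL_n$. Every component of $X$ has dimension at least $n(n-1)/2+m$. The essentially self-dual representations, when there are any, typically move in $m(m+1)$ dimensions.

\bigskip

We show (Theorem~\ref{bound}) that $m(m+1)$ is as far as a family of automorphic forms can go, whether it is self-dual or not. Precisely, let $Y\subset X$ be an irreducible closed subscheme in whose rigid analytic fibre the classical points are Zariski-dense. If $Y$ contains one Hida curve that is non-degenerate at $p$ (Definition~\ref{hida}), then
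$$\dim Y\leq m(m+1).$$
If this one curve is essentially self-dual, then {\it all of $Y$ is essentially self-dual} (Theorem~\ref{selfdual}). The last statement uses the vanishing of one adjoint Selmer group, which is known in many cases by the work of A'Campo \cite{AC}.

The background is the conjecture of Ash, Pollack and Stevens \cite{APS}, and its analog by Calegari and Mazur \cite{CM}, according to which a $p$-adic family with dense classical points should be explained by a self-duality. These papers, like those of Serban \cite{Serban} and Childers \cite{Chi}, deal with the ordinary locus. They produce particular Hida families, or ordinary deformation spaces, whose weights do not have the symmetry that the weights of cusp forms must have. Bella\"iche \cite{B} found rigid forms of another kind on $\mathrm U(2,1)$, by confronting a linear relation between Hodge--Tate weights with the local constancy of slopes. We too exploit a linear relation between weights. But we use it when the Hida family is full of classical points, and what it obstructs is the directions {\it transverse} to the ordinary locus.

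We do not prove the conjecture of Ash, Pollack and Stevens itself. Nothing below excludes a non self-dual Hida family with dense classical points. Also, our families are closed subschemes of $X$, which components of positive slope of an eigenvariety need not be.

\bigskip

Our other result concerns $X$ as a whole. For $n=2$, Gouv\^ea and Mazur \cite{GM} showed by their infinite fern that classical points are dense in unobstructed deformation spaces. This has been extended to {\it polarized} deformation spaces in higher rank \cite{Ch,HMS,HS}. Without a polarization density is expected to fail (see the introduction of \cite{HS}). We prove that it does (Theorem~\ref{sparse}): for every $n\geq3$, {\it the classical points are nowhere dense in each component of $X$ through an ordinary classical point}, as soon as one suitable extension in the local representation of that point at $p$ is non-split. No smoothness of $X$ and no form of Leopoldt's conjecture is assumed. All three theorems apply, for every $n\geq 3$, to the symmetric powers of an elliptic curve without complex multiplication (Remark~\ref{example}).

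The method is to follow the Hida curve to points of finite order weight, where the Sen operator is, up to a scalar, regular nilpotent. At such a point the symmetry of the weights, expanded to high order along the curve, forces a symmetry on every graded piece of the normal space to the ordinary locus. These points are Zariski-dense in the curve as a scheme, so the resulting bound holds generically.

Several ingredients are borrowed. The use of weight one specializations goes back to Mazur and Wiles \cite{MW} and to Ghate and Vatsal \cite{GV}. The passage from an ideal of reducibility to extension classes is that of Bella\"iche and Chenevier \cite[Chapter 1]{BC}. The principle that a constraint on infinitesimal characters is very costly for an integral object is known for Iwasawa modules, from the work of Ardakov and Wadsley, of Dospinescu, Pa\v sk\=unas and Schraen, of Fu, and of Sorgdrager \cite{AW,DPS,Fu,Sor}. It guided us, though we use none of their results.

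\section{Preliminaries}

\subsection{Notation}

Put $d=[F:\Q]$. Let $c$ be the complex conjugation of $F$, trivial if $F$ is totally real, and $F^+$ its fixed field. The letter $v$ always denotes a place above $p$, and $\bar v$ is its conjugate. The decomposition group $G_v$ is $G_{\Q_p}$. We fix an element $\gamma_v$ of its inertia subgroup with $\epsilon(\gamma_v)=1+p$, where $\epsilon$ is the cyclotomic character. We set $N=dn(n-1)/2$ and
$$(r,\nu)=\begin{cases}(dm,\ dm^2)&\text{if $F$ is totally real,}\\ (d(n-1)/2,\ N/2)&\text{if $F$ is imaginary.}\end{cases}$$
On the pairs $(v,i)$ with $1\leq i\leq n-1$ we have the involution $(v,i)^*=(\bar v,n-i)$. It has $r$ orbits. It is the identity only when $F$ is totally real and $n=2$.

We fix $\iota:\bar\Q_p\simeq\mathbb C$, and a finite extension $L$ of $\Q_p$ with ring of integers $\OO$. We enlarge $L$ when convenient, replacing an irreducible scheme by a suitable component of its base change.

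\subsection{The deformation space}

A regular algebraic cuspidal representation $\pi$ of $\GL_n(\mathbb A_F)$ has a Galois representation $r_\iota(\pi)$ \cite{HLTT,Sch}. Let $S$ be a finite set of places, stable by $c$ and containing those above $p$ and $\infty$. We fix an $n$-dimensional representation $\bar\rho$ of $G_{F,S}$ over the residue field of $\OO$. {\it Throughout the paper} it satisfies the usual hypotheses of ordinary automorphy lifting (see \cite{ACC,MT} for the terminology):
\begin{itemize}
\item $\bar\rho$ is absolutely irreducible and decomposed generic, $\bar\rho(G_{F(\zeta_p)})$ is adequate, and some element of $G_F-G_{F(\zeta_p)}$ has scalar image;
\item $\bar\rho$ is the reduction of $r_\iota(\pi_0)$ for an $\iota$-ordinary regular algebraic cuspidal $\pi_0$.
\end{itemize}
Fix a lift $\psi:G_{F,S}\to\OO^\times$ of $\det\bar\rho$. Let $\rho:G_{F,S}\to\GL_n(R)$ be the universal deformation of determinant $\psi$, and $X=\Spec R[1/p]$. A closed subscheme $Y$ of $X$ has a rigid analytic fibre $Y^\rig$, with the same closed points and the same completed local rings.

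We use the following standard properties of a domain $A$ of characteristic zero which is finite over $R$. It is a complete local ring. The scheme $\Spec A[1/p]$ is catenary and has the same dimension at all its closed points, and these are uncountable in number if the dimension is positive. Its rigid fibre is reduced and irreducible \cite[\S2.3]{Con}.

\begin{fact}\label{mazur}
Every irreducible component of $X$ has dimension at least $N+r$.
\end{fact}
This is Mazur's presentation of $R$ \cite{Ma}, together with the global Euler characteristic formula for $\ad^0\bar\rho$. A complex place contributes $n^2-1$. At a real place, complex conjugation has trace $0$ or $\pm1$ on $r_\iota(\pi_0)$ by \cite{CL}, so the contribution is $2m(n-m)=n(n-1)/2+m$.

\subsection{Sen operators}

In this subsection $G=G_v$ and $\gamma=\gamma_v$. To a continuous finite-dimensional $\Q_p$-representation $V$ of $G$, Sen attaches an endomorphism $\Theta$ of $V\otimes\Cp$. It is functorial, it acts as a derivation on tensor products, and it commutes with the semi-linear action of $G$.

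\begin{fact}[Sen]\label{sen}
\begin{itemize}
\item[(i)] Given finitely many representations, there is an element of the group algebra $\Cp[G]$ that acts as $\Theta$ on all of them.
\item[(ii)] $\Theta=0$ if and only if inertia acts through a finite group.
\item[(iii)] On a character $\chi$ with values in a finite $\Q_p$-algebra, $\Theta$ is the weight $\log\chi(\gamma)/\log(1+p)$.
\item[(iv)] For a representation over an affinoid algebra, the characteristic polynomials of $\Theta$ on the finite-dimensional specializations are the images of one polynomial with coefficients in that algebra.
\end{itemize}
\end{fact}
By \cite[Theorem 11]{Sen1}, the Lie algebra of the image of inertia is the smallest $\Q_p$-subspace whose $\Cp$-span contains $\Theta$. This gives (ii). Applied to a direct sum it gives (i), since the Lie algebra lies in the linear span of the image. Assertion (iii) follows from the definition, and for (iv) see \cite{Sen2} and \cite[\S2]{Ki}.

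Let $k$ be a finite extension of $\Q_p$, and $\chi,\chi':G\to k^\times$ characters with $\chi(\gamma)\neq\chi'(\gamma)$. Let $E(\chi,\chi')$ be the space of continuous $f:G\to k$ such that
$$f(gg')=\chi(g)f(g')+f(g)\chi'(g'),\qquad f(\gamma)=0.$$
It is isomorphic to $H^1(G,\chi/\chi')$. So by Tate duality it is a line, unless $\chi/\chi'=\epsilon$. Given an embedding $k\subset\Cp$, let $\theta(f)\in\Cp$ be the upper right entry of the Sen operator of $\left(\begin{smallmatrix}\chi&f\\0&\chi'\end{smallmatrix}\right)$. By Fact~\ref{sen}(i), it is $k$-linear in $f$.

\begin{lemma}\label{nonzero}
If $\chi$ and $\chi'$ have the same weight, then $E(\chi,\chi')$ is a line, and $\theta$ is injective on it.
\end{lemma}
\begin{proof}
The weight of $\epsilon$ is $1$, whence the first assertion. Suppose $\theta(f)=0$, and twist the extension by $\chi'^{-1}$. The Sen operator is then zero on the factor of $V\otimes_{\Q_p}\Cp$ given by our embedding. As $G$ permutes the factors transitively, it is zero. So inertia acts through a finite group, hence as the sum of two distinct characters. Its two eigenlines are stable by $G$. The extension therefore splits, and $f=0$.
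\end{proof}

\subsection{Classical points}

A closed point $x$ of $X$ is {\it classical} if $\rho_x\simeq r_\iota(\pi)$ for a regular algebraic cuspidal $\pi$.

\begin{fact}\label{lgc}
The representation $r_\iota(\pi)$ is de Rham above $p$, with the Hodge--Tate weights predicted by $\pi_\infty$. At every finite place its Weil--Deligne representation agrees, up to semi-simplification, with the one attached to $\pi$ by the local Langlands correspondence.
\end{fact}
Away from $p$ this is \cite{Va}. Above $p$ it is the main theorem of \cite{AHTW}, to which the totally real case reduces by a quadratic base change.

For a point of $X$ with values in a finite $L$-algebra, let $\Theta_v$ be the {\it trace-free part} of the Sen operator of its restriction to $G_v$. We call the point {\it pure} if
\begin{equation}\label{pure}
\Theta_v\text{ and }-\Theta_{\bar v}\text{ have the same characteristic polynomial, for all }v.
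\end{equation}
By Fact~\ref{lgc} and Clozel's purity lemma \cite[Lemme 4.9]{Cl}, classical points are pure.

\subsection{The ordinary locus}\label{ordinary}

Let $\tilde R$ be the finite free $R$-algebra over which the characteristic polynomial of each $\rho(\gamma_v)$ is universally factored as $\prod_{i=1}^n(Z-x_{v,i})$. Let $\tilde X$ be the open subscheme of $\Spec\tilde R[1/p]$ where $x_{v,i}\neq x_{v,j}$ for all $v$ and $i\neq j$. It is \'etale over $X$. For $Y\subset X$, we write $\tilde Y$ for its inverse image.

On a small enough affine open $\Spec B$ of $\tilde Y$ the eigenlines of $\rho(\gamma_v)$ are free. Thus $\rho|_{G_v}$ is a homomorphism $\rho_v:G_v\to\GL_n(B)$ with
$$\rho_v(\gamma_v)=\mathrm{diag}(x_{v,1},\dots,x_{v,n}).$$
For $h\geq1$, let $I_h$ be the ideal generated by the entries $\rho_v(g)_{ji}$ with $j-i\geq h$, for all $v$ and $g$. Put $I=I_1$. These ideals do not depend on the bases of the eigenlines. The {\it ordinary locus} $Y^\ord\subset\tilde Y$ is the closed subscheme defined by $I$. It may be non-reduced.

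On $Y^\ord$, $\rho_v$ is upper triangular, with diagonal characters $\chi_{v,i}$. We put
$$t_{v,i}=x_{v,i}/x_{v,i+1}.$$
At a closed point of $Y^\ord$ the $x_{v,i}$ are principal units, since $\gamma_v$ generates a pro-$p$ subgroup of $G_v^{\mathrm{ab}}$. Such a point is {\it arithmetic} if for each $v$ the weights of $\chi_{v,1},\dots,\chi_{v,n}$ are strictly decreasing integers.

A point of $Y^\ord$ is {\it non-split at $(v,i)$} if the function $g\mapsto\rho_v(g)_{i,i+1}$ is not zero there. Equivalently, the extension of $\chi_{v,i+1}$ by $\chi_{v,i}$ that occurs in $\rho_v$ does not split. This is an open condition.

The number of equations of $Y^\ord$ is controlled as follows. Let $\varphi:B\to D$ be a homomorphism to a domain, with $\varphi(I)=0$. Put
$$M=\Hom_B(I,D),\qquad M_h=\{\lambda\in M:\lambda(I_{h+1})=0\},$$
so that $0=M_0\subset\dots\subset M_{n-1}=M$. Every $\lambda\in M$ kills $I^2$. For $\lambda\in M_h$ and $1\leq i\leq n-h$, set
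$$f^\lambda_{v,i}(g)=\lambda\big(\rho_v(g)_{i+h,i}\big).$$
These functions all vanish if and only if $\lambda\in M_{h-1}$. In the sum
$$\rho_v(gg')_{i+h,i}=\sum_l\rho_v(g)_{i+h,l}\,\rho_v(g')_{l,i},$$
the terms with $l\neq i,i+h$ lie in $I_{h+1}+I^2$. Therefore
\begin{equation}\label{cocycle}
f^\lambda_{v,i}(gg')=\chi_{v,i+h}(g)f^\lambda_{v,i}(g')+f^\lambda_{v,i}(g)\chi_{v,i}(g'),\qquad f^\lambda_{v,i}(\gamma_v)=0 .
\end{equation}
By the Artin--Rees lemma, the specializations of $f^\lambda_{v,i}$ at closed points are continuous.

\begin{lemma}\label{Neq}
At an arithmetic point, $I$ is generated by $N$ elements.
\end{lemma}
\begin{proof}
Take for $D$ the residue field. By \eqref{cocycle}, $M_h/M_{h-1}$ embeds in $\bigoplus_{v,i}E(\chi_{v,i+h},\chi_{v,i})$. Each summand is a line, as $\chi_{v,i+h}/\chi_{v,i}$ has negative weight. So $\dim M\leq\sum_h d(n-h)=N$, and we conclude by Nakayama's lemma.
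\end{proof}

\subsection{Ordinary automorphic representations}

Suppose that a representation of $G_v$ has an increasing filtration such that an open subgroup of inertia acts on the graded pieces by strictly decreasing powers of $\epsilon$. Then it is potentially semi-stable \cite[1.28]{Ne}. The ordinary automorphy lifting theorem (\cite[Theorem 1.3]{MT}, extending \cite[Theorem 6.1.2]{ACC}) thus gives:

\begin{fact}\label{lifting}
At an arithmetic point $z$ we have $\rho_z\simeq r_\iota(\pi)$, where $\pi$ is regular algebraic, cuspidal and $\iota$-ordinary. Moreover $\pi$ is unramified at every place outside $S$ where $\pi_0$ is.
\end{fact}

We also need the finiteness of Hida's Hecke algebra (\cite{Hi}; see also \cite[\S6]{KT}). Let $T_0$ be the diagonal torus of $\GL_n(\OO_F\otimes\Z_p)$.

\begin{fact}[Hida]\label{hidafinite}
For each tame level $K^p$ there is a finite $\OO[[T_0]]$-algebra $\mathbb T$, with elements $\tau_w$ for almost all places $w$, that has the following property. Every $\iota$-ordinary regular algebraic cuspidal $\pi$ of tame level $K^p$ defines a continuous homomorphism $\mathbb T\to\bar\Q_p$ with $\tau_w\mapsto\tr r_\iota(\pi)(\mathrm{Frob}_w)$. Its restriction to $T_0$ is the product of the algebraic character given by the weight of $\pi$ and a finite order character coming from the Jacquet module of $\pi_p$.
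\end{fact}

\section{The dimension of a family with dense classical points}

\subsection{Definition of a family}

\begin{definition}\label{family}
A {\it family} is an irreducible and reduced closed subscheme $Y$ of $X$. It is {\it classical} if the classical points are Zariski-dense in $Y^\rig$. A reduced closed subscheme of $X$ is {\it pure} if all its closed points are pure.
\end{definition}

By Fact~\ref{sen}(iv), condition \eqref{pure} is the vanishing of finitely many analytic functions on $X^\rig$. Hence {\it a classical family is pure}. Moreover, if $Y$ is pure these functions are zero on the reduced space $Y^\rig$. So \eqref{pure} holds at all points of $Y$ with values in a finite $L$-algebra.

\begin{definition}\label{hida}
A {\it Hida curve} in $Y$ is given by a normal domain $\II$, finite over its subring $\OO[[T]]$, and a continuous $\OO$-algebra homomorphism $\tilde R\to\II$, such that:
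\begin{itemize}
\item[(a)] each $t_{v,i}$ maps to a root of unity times $(1+T)^{a_{v,i}}$, for some positive integer $a_{v,i}$;
\item[(b)] the image $\eta$ of the generic point of $\Spec\II$ lies in $Y^\ord$;
\item[(c)] some closed point of $\Spec\II[1/p]$ maps to an arithmetic point.
\end{itemize}
It is {\it non-degenerate} if $\eta$ is non-split at every $(v,i)$.
\end{definition}

By (a), $\II$ is finite over $\tilde R$, so the closure of $\eta$ in $\tilde X$ has dimension $1$. The basic example is the $(n-1)$-th symmetric power of a Hida family of modular forms, twisted so as to have constant determinant. Proposition~\ref{curves} below gives many others.

\subsection{Rigidity}

\begin{theorem}\label{bound}
Let $Y$ be a classical family, or more generally a pure one. If $Y$ contains a non-degenerate Hida curve, then $\dim Y\leq r+\nu$.
\end{theorem}

We bound separately the dimension and the codimension of $Y^\ord$. Choose a pair $(v,i)$ in each orbit of the involution $*$, and call $u_1,\dots,u_r$ the corresponding functions $t_{v,i}$.

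\begin{lemma}\label{orddim}
Let $Y$ be pure, and $z$ an arithmetic point of $Y^\ord$.
\begin{itemize}
\item[(i)] Each $t_{v,i}/t_{\bar v,n-i}$ is a root of unity in the local ring $\OO_{Y^\ord,z}$.
\item[(ii)] The point $z$ is isolated in its fibre for $(u_1,\dots,u_r)$. In particular $\dim\OO_{Y^\ord,z}\leq r$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $z$ is $L$-rational. Over an Artinian quotient of the local ring, $\Theta_v$ is triangular. Its diagonal entries $\kappa_{v,i}$ have sum zero and satisfy
$$\kappa_{v,i}-\kappa_{v,i+1}=\log t_{v,i}/\log(1+p).$$
Their values at $z$ are strictly decreasing rational numbers. So \eqref{pure}, and the uniqueness of the lifting of simple roots, give $\kappa_{v,i}=-\kappa_{\bar v,n+1-i}$. Thus $t_{v,i}/t_{\bar v,n-i}$ has logarithm zero. Its value at $z$ is then a root of unity, of order $e$ say. Its $e$-th power is $1$ in every Artinian quotient, hence in the local ring. This is (i).

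By (i), the fibre in (ii) coincides near $z$ with the locus where all the $t_{v,i}$ have the same value as at $z$. Since the determinant is fixed, every closed point of this locus has the same weights as $z$. It is therefore classical by Fact~\ref{lifting}. There are only countably many classical points, so the locus has dimension $0$.
\end{proof}

The next proposition is the main point. Its proof involves only the restrictions of $\rho$ to the groups $G_v$.

\begin{prop}\label{normal}
Let $Y$ be a pure reduced closed subscheme of $X$, and $\eta\in Y^\ord$ the generic point of a Hida curve. Let $I_\eta\subset\OO_{\tilde Y,\eta}$ be the ideal of $Y^\ord$.
\begin{itemize}
\item[(i)] If the curve is non-degenerate, $I_\eta$ is generated by $\nu$ elements.
\item[(ii)] If $\eta$ is non-split at one pair $(v,i)\neq(v,i)^*$, then $I_\eta$ is generated by $N-1$ elements.
\end{itemize}
\end{prop}

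\begin{proof}
{\it Step 1: choice of a point of finite order weight.}
Take a neighborhood $\Spec B$ of $\eta$ as in \S\ref{ordinary}. The point $\eta$ specializes to an arithmetic point. By Lemma~\ref{orddim}(i) we may therefore shrink $\Spec B$ so that
\begin{equation}\label{roots}
t_{v,i}/t_{\bar v,n-i}\text{ is a root of unity in }B/I\text{ for all }(v,i).
\end{equation}
The curve gives a map $\varphi:B\to D$, where $D$ is a Dedekind domain obtained from $\II[1/p]$ by inverting one element. Define $M$ and $M_h$ as in \S\ref{ordinary}. The minimal number of generators of $I_\eta$ is the rank of the finite $D$-module $M$.

The map $\lambda\mapsto(f^\lambda_{v,i}(g))_{v,i,g}$ is injective on $M_h/M_{h-1}$, and finitely many $g$ suffice for this. So it remains injective modulo all but finitely many maximal ideals of $D$. On the other hand, $1+T$ is a root of unity at infinitely many closed points of $\Spec D$. We can thus choose such a point $y$, with residue field $k$, so that:
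\begin{itemize}
\item for every $h$, the map $\lambda\mapsto(f^\lambda_{v,i}\bmod y)_{v,i}$ is injective on $(M_h/M_{h-1})\otimes k$;
\item $D$ is unramified over $\OO[[T]]$ at $y$;
\item $y$ is non-split at each pair $(v,i)$ at which $\eta$ is.
\end{itemize}
At $y$, the characters $\chi_{v,1},\dots,\chi_{v,n}$ have the same weight, and take distinct values on $\gamma_v$. Fix an embedding $k\subset\Cp$. For $\lambda\in M_h$ put $\theta_{v,i}(\lambda)=\theta(f^\lambda_{v,i}\bmod y)$, which makes sense by \eqref{cocycle}. By Lemma~\ref{nonzero}, $\theta$ induces an isomorphism $E(\chi_{v,i+h},\chi_{v,i})\otimes_k\Cp\simeq\Cp$. We obtain a $\Cp$-linear injection
\begin{equation}\label{inj}
(\theta_{v,i})_{v,i}:(M_h/M_{h-1})\otimes_D\Cp\hookrightarrow\Cp^{\,d(n-h)} .
\end{equation}
It remains to find linear equations for its image.

\medskip
{\it Step 2: the Sen operators near $y$.}
Let $\mm\subset B$ be the maximal ideal below $y$, and $k_0\subset k$ its residue field. Each $B/\mm^l$ is canonically a $k_0$-algebra. The ring
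$$\BB=\varprojlim_l\ (B/\mm^l)\otimes_{k_0}\Cp$$
is Noetherian, local, and flat over $B$. The same construction for $D$ gives $\Cp[[s]]$, where $s=\log(1+T)/\log(1+p)$. The map $\varphi$ extends to $\BB\to\Cp[[s]]$. By flatness, each $\lambda\in M$ extends to a $\BB$-linear map $I\BB\to\Cp[[s]]$.

The trace-free Sen operators modulo the $\mm^l$ define matrices $\Theta_v\in M_n(\BB)$ which satisfy \eqref{pure}. Write $\Theta_v=U_v+V_v$, with $U_v$ upper triangular and $V_v$ strictly lower triangular. Let $\kappa_{v,i}$ be the diagonal entries. Modulo any $\mm^l$ and up to a scalar, $\Theta_v$ is a $\Cp$-linear combination of the $\rho_v(g)$. By Fact~\ref{sen}(i), we may take a combination that also computes the Sen operators of finitely many given two-dimensional representations. This has four consequences.

\begin{itemize}
\item[(A)] The entry $(V_v)_{ji}$ lies in $I_{j-i}\BB$. Indeed, ideals of $\BB$ are closed.

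\item[(B)] For $\lambda\in M_h$ we have $\lambda((V_v)_{i+h,i})\equiv\theta_{v,i}(\lambda)\bmod s$. To see this, take $l$ so large that $I\BB\cap\mm^l\BB\subset\mm I\BB$.

\item[(C)] Let $b_{v,i}\in\Cp$ be the value of $(U_v)_{i,i+1}$ at $y$. If $y$ is non-split at $(v,i)$, then $b_{v,i}\neq0$ by Lemma~\ref{nonzero}.

\item[(D)] We have $\kappa_{v,i}-\kappa_{v,i+1}\equiv\log t_{v,i}/\log(1+p)\bmod I\BB$.
\end{itemize}

Since $\sum_i\kappa_{v,i}=0$, (D) and \eqref{roots} imply
$$\delta_{v,i}:=\kappa_{v,i}+\kappa_{\bar v,n+1-i}\in I\BB .$$
With Definition~\ref{hida}(a), they also imply that $\varphi(\kappa_{v,i})=\mu_{v,i}\,s$, for rational numbers $\mu_{v,i}$ such that
$$\mu_{v,1}>\dots>\mu_{v,n},\qquad \mu_{\bar v,n+1-i}=-\mu_{v,i}.$$

\medskip
{\it Step 3: leading terms.}
Fix $h\geq1$, $\lambda\in M_h$, and an integer $e\geq h$. Purity gives
$$\tr\Theta_v^{e+1}+(-1)^e\tr\Theta_{\bar v}^{e+1}=0.$$
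Modulo $I^2\BB$ this reads
\begin{equation}\label{expand}
\sum_i\Big(\kappa_{v,i}^{e+1}-(-\kappa_{\bar v,n+1-i})^{e+1}\Big)
+(e+1)\Big(\tr(U_v^eV_v)+(-1)^e\tr(U_{\bar v}^eV_{\bar v})\Big)\equiv0 .
\end{equation}
We apply $\lambda$ to \eqref{expand} and compute modulo $s^{e-h+1}$.

The $i$-th term of the first sum is $\delta_{v,i}$ times a homogeneous polynomial of degree $e$ in the $\kappa$'s. Its image under $\lambda$ is divisible by $s^e$, so it does not contribute.

Next,
$$\lambda(\tr(U_v^eV_v))=\sum_{i<j}\varphi(U_v^e)_{ij}\;\lambda((V_v)_{ji}).$$
The terms with $j-i>h$ vanish by (A). The entry $(U_v^e)_{ij}$ is a sum of products of $e$ entries of $U_v$, of which at most $j-i$ are off the diagonal. Under $\varphi$, each diagonal factor becomes a multiple of $s$. So the terms with $j-i<h$ do not contribute either.

For $j=i+h$, the only products that contribute have $h$ factors off the diagonal. These factors must be the entries $(i,i+1),\dots,(i+h-1,i+h)$. Write $H_a$ for the complete homogeneous symmetric polynomial of degree $a$, and put
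$$w_{v,i}=b_{v,i}\,b_{v,i+1}\cdots b_{v,i+h-1}\;\theta_{v,i}(\lambda).$$
Using (B), we find
$$\lambda(\tr(U_v^eV_v))\equiv s^{e-h}\sum_{i=1}^{n-h}H_{e-h}(\mu_{v,i},\dots,\mu_{v,i+h})\,w_{v,i}\pmod{s^{e-h+1}} .$$
In the same formula for $\bar v$, replace $i$ by $n+1-h-i$. The arguments of $H_{e-h}$ become $-\mu_{v,i},\dots,-\mu_{v,i+h}$. So \eqref{expand} yields
$$\sum_{i=1}^{n-h}H_{e-h}(\mu_{v,i},\dots,\mu_{v,i+h})\,\big(w_{v,i}+(-1)^hw_{\bar v,n+1-h-i}\big)=0 .$$
Multiply by $Z^{-e-1}$ and sum over all $e\geq h$. We get the identity of rational functions
$$\sum_{i=1}^{n-h}\frac{w_{v,i}+(-1)^hw_{\bar v,n+1-h-i}}{(Z-\mu_{v,i})\cdots(Z-\mu_{v,i+h})}=0 .$$
The $i$-th denominator vanishes at $\mu_{v,i}$, and the later ones do not. By induction on $i$, all the numerators are zero:
\begin{equation}\label{mirror}
w_{\bar v,\,n+1-h-i}=(-1)^{h+1}\,w_{v,i}\qquad\text{for all $v$ and }1\leq i\leq n-h .
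\end{equation}

\medskip
{\it Step 4: counting.}
Assume that the curve is non-degenerate. By (C) no $b_{v,i}$ is zero. So by \eqref{inj}, the rank of $M_h/M_{h-1}$ is at most the dimension $\nu_h$ of the space of solutions of \eqref{mirror}.

If $F$ is imaginary, then $v\neq\bar v$ and $\nu_h=d(n-h)/2$. If $F$ is totally real, the map $i\mapsto n+1-h-i$ has a fixed point when $n-h$ is odd, and \eqref{mirror} kills that coordinate exactly when $h$ is even. Hence $\nu_h=d\lceil(n-h)/2\rceil$ for $n$ even, and $\nu_h=d\lfloor(n-h)/2\rfloor$ for $n$ odd. In every case $\sum_{h=1}^{n-1}\nu_h=\nu$. This proves (i).

For (ii), take $h=1$ in \eqref{mirror}. We get
$$b_{v,i}\,\theta_{v,i}=b_{\bar v,n-i}\,\theta_{\bar v,n-i}.$$
This equation is non-trivial, because $b_{v,i}\neq0$ and the two pairs are distinct. So $M_1$ has rank at most $d(n-1)-1$. For $h>1$, \eqref{inj} bounds the rank of $M_h/M_{h-1}$ by $d(n-h)$. The total is at most $N-1$.
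\end{proof}

Now let $Y$ be any pure family containing a Hida curve. The local ring $\OO_{\tilde Y,\eta}$ has dimension $\dim Y-1$. Its quotient by $I_\eta$ has dimension at most $r-1$, by Lemma~\ref{orddim}(ii) at an arithmetic point of the curve. Krull's theorem gives
\begin{equation}\label{krull}
\dim Y\leq r+(\text{number of generators of }I_\eta).
\end{equation}
Theorem~\ref{bound} follows from \eqref{krull} and Proposition~\ref{normal}(i).

\begin{remark}
For $F=\Q$, $\nu_h$ is the number of positive roots of height $h$ of $\mathrm{Sp}_{2m}$ or of $\mathrm{SO}_{2m+1}$, according to the parity of $n$. The equations \eqref{mirror} have the shape of those which define these Lie algebras inside $\mathfrak{gl}_n$. No pairing was assumed: they come from the symmetry of the weights alone.
\end{remark}

\section{Self-duality and failure of density}

\subsection{Families through a self-dual curve}

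Let $\xi$ be a character of $G_{F^+}$. We say that a closed point $z$ of $X$ is {\it $\xi$-polarized} if $\rho_z^c\simeq\rho_z^\vee\otimes\xi$, with the following signs.
\begin{itemize}
\item If $F$ is totally real and $n$ is odd, the pairing is orthogonal.
\item If $F$ is totally real and $n$ is even, it is symplectic and $\xi$ is totally odd.
\item If $F$ is imaginary, $(\rho_z,\xi)$ is polarized and totally odd in the sense of \cite[\S2.1]{BLGGT}. This is the sign of the representations that come from unitary groups \cite{BCsign}.
\end{itemize}
We write $H^1_g$ for the space of classes that are de Rham above $p$.

\begin{theorem}\label{selfdual}
Consider a non-degenerate Hida curve in $X$ whose closed points are $\xi$-polarized. Assume that $H^1_g(G_{F,S},\ad^0\rho_z)=0$ at one of its arithmetic points $z$. Then among the pure families containing this curve there is a largest one. It has dimension $r+\nu$, and $\rho_y^c\simeq\rho_y^\vee\otimes\xi$ at each of its closed points $y$.

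In particular, every classical family that contains the curve is essentially (conjugate) self-dual.
\end{theorem}

\begin{proof}
Let $X^\xi\subset X$ be defined by the equations $\tr\rho^c(g)=\xi(g)\tr\rho(g^{-1})$. Its closed points satisfy $\rho_y^c\simeq\rho_y^\vee\otimes\xi$, so they are pure.

At a $\xi$-polarized point, $X^\xi$ has dimension at least $r+\nu$. Indeed, its completed local ring surjects onto the ring of polarized deformations with fixed determinant. The dimension of the latter is bounded below by an Euler characteristic, as in Fact~\ref{mazur} (see \cite[\S2]{CHT} for the imaginary case). Each real place of $F^+$ contributes the dimension of the $(-1)$-eigenspace of complex conjugation. This is $m(m+1)$ on $\mathfrak{so}_{2m+1}$ and on $\mathfrak{sp}_{2m}$, and $n(n+1)/2-1$ on $\mathfrak{sl}_n$ in the imaginary case. The sum is $r+\nu$.

Applying this at a general closed point of the curve, we find a component $P$ of $X^\xi$ that contains the curve and has dimension at least $r+\nu$. Let $Y$ be any pure family containing the curve. Give $W=Y\cup P$ its reduced structure. Then $W$ is pure.

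We claim that $W^\ord$ is regular of dimension $r$ at $z$. Take a tangent vector at $z$ along which $u_1,\dots,u_r$ are constant. By Lemma~\ref{orddim}(i), and because the determinant is fixed, the $\chi_{v,i}$ are constant on inertia along it. The corresponding deformation of $\rho_z$ is then de Rham, by the criterion recalled before Fact~\ref{lifting}. So it is trivial. The tangent space thus has dimension at most $r$. In the other direction, $\OO_{\tilde W,\eta}$ has dimension at least $r+\nu-1$. By Proposition~\ref{normal}(i), $\OO_{W^\ord,\eta}$ has dimension at least $r-1$, so $\OO_{W^\ord,z}$ has dimension at least $r$. This proves the claim.

By localization, $\OO_{W^\ord,\eta}$ is regular of dimension $r-1$. Using Proposition~\ref{normal}(i) again, the maximal ideal of $\OO_{\tilde W,\eta}$ is generated by $r-1+\nu$ elements. So this ring is regular of dimension $r+\nu-1$. As $\tilde W\to W$ is \'etale, only one irreducible component of $W$ contains the curve, and it has dimension $r+\nu$. It must be $P$. Hence $Y\subset P$.
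\end{proof}

\subsection{Hida curves in the ordinary locus}

\begin{prop}\label{curves}
Let $Y$ be pure. Let $O$ be an irreducible component of $Y^\ord$, of dimension $r$, that contains an arithmetic point $z$. Then every non-empty open subset of $O$ contains the generic point of a Hida curve.
\end{prop}

\begin{proof}
We may assume that $z$ is $L$-rational. Let $A$ be the image of $\tilde R$ in the function field of $O$. It is a complete local domain, and $O$, with its reduced structure, is open in $\Spec A[1/p]$. The $x_{v,i}$ are principal units of $A$. We thus have a map
$$\Lambda=\OO[[u_1-1,\dots,u_r-1]]\longrightarrow A .$$
By Lemma~\ref{orddim}(i), each $t_{v,i}$ is one of the $u_j$ times a root of unity of $\OO$. Moreover $x_{v,i}^n$ is $\psi(\gamma_v)$ times a monomial in the $t_{v,j}^{\pm1}$. Since $p\nmid n$, the image of $\Lambda$ contains all the $x_{v,i}$.

We first show that $A$ is finite over $\Lambda$. For $k\in(n\Z_{\geq0})^r$, let $\omega_k$ be the point of $\Spec\Lambda[1/p]$ given by $u_j=u_j(z)(1+p)^{k_j}$. Let $\Sigma$ be the set of closed points of $\Spec A[1/p]$ above some $\omega_k$. At a point of $\Sigma$ we have
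$$x_{v,i}=x_{v,i}(z)\,(1+p)^{e_{v,i}},$$
with integers $e_{v,1}\geq\dots\geq e_{v,n}$ that depend linearly on $k$. So the points of $\Sigma$ are arithmetic points of $O$.

The set $\Sigma$ is Zariski-dense in $\Spec A$. Indeed, by Lemma~\ref{orddim}(ii) the map of rigid fibres is quasi-finite at $z$. It therefore restricts to a finite map from an affinoid neighborhood of $z$ to a polydisc around $\omega_0$. An irreducible component of this neighborhood has dimension $r$, so it surjects onto the polydisc. The $\omega_k$ are Zariski-dense in the polydisc, so $\Sigma$ is dense in that component. Finally, no non-zero element of $A$ vanishes on that component, again because its dimension is $r$.

By Fact~\ref{lifting}, the points of $\Sigma$ come from $\iota$-ordinary cuspidal representations $\pi$, unramified outside a fixed finite set. Let $w\nmid p$. The Swan conductor at $w$ of a lift of $\bar\rho$ is that of $\bar\rho$, so Fact~\ref{lgc} bounds the conductor of $\pi_w$. The $\pi$ thus have a common tame level.

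Above $p$, the finite order parts of the $\chi_{v,i}$ on inertia take finitely many values on $\Sigma$. By Fact~\ref{lgc}, so does the finite order character in Fact~\ref{hidafinite}. Replace $\Sigma$ by a dense subset on which this character, and the $e_{v,i}$ modulo $p-1$, are constant. The characters of $T_0$ attached to the points of $\Sigma$ are now the specializations of a single character $T_0\to\Lambda^\times$.

Each $\tau_w$ satisfies a monic polynomial over $\OO[[T_0]]$. The image of that polynomial in $\Lambda[Z]$ kills $\tr\rho(\mathrm{Frob}_w)$ at every point of $\Sigma$, hence in $A$. Since $\bar\rho$ is absolutely irreducible, finitely many of these traces generate $R$ topologically. So $A$ is topologically generated over $\Lambda$ by finitely many integral elements, and is finite over $\Lambda$. Comparing dimensions, $\Lambda\to A$ is injective.

Now let $f\in A$ be non-zero. The ideal $fA$ contains a non-zero $g\in\Lambda$. Choose $k$ with $g(\omega_k)\neq0$. Write the coordinates of $\omega_k$ as $\zeta_j(1+p)^{a_j}$, with $\zeta_j$ a root of unity and $a_j$ a positive integer. Map $\Lambda$ to $\OO[[T]]$ by $u_j\mapsto\zeta_j(1+T)^{a_j}$. Let $\II$ be the normalization of a component of $A\otimes_\Lambda\OO[[T]]$ that dominates $\OO[[T]]$. Then $g$, and hence $f$, is non-zero in $\II$. The points above $T=p$ are arithmetic. So $\II$ is a Hida curve, and its generic point lies in the open subset $f\neq0$ of $O$.
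\end{proof}

\subsection{Failure of density}

\begin{theorem}\label{sparse}
Let $x$ be a classical point of $X$ which is ordinary, that is, the image of an arithmetic point $z$ of $X^\ord$. Assume that $z$ is non-split at one pair $(v,i)\neq(\bar v,n-i)$. Let $Y$ be any irreducible component of $X$ through $x$. Then the classical points of $Y$ lie in a nowhere dense closed analytic subset of $Y^\rig$.
\end{theorem}

\begin{proof}
The pure points form a closed analytic subset of the irreducible space $Y^\rig$, and it contains the classical points. So it is enough to show that $Y$ is not pure. Suppose that it is.

By Fact~\ref{mazur}, $\dim Y\geq N+r$. Let $O$ be a component of $Y^\ord$ through $z$. It has dimension at least $r$ by Lemma~\ref{Neq}, and at most $r$ by Lemma~\ref{orddim}(ii). The points of $O$ that are non-split at $(v,i)$ form an open subset containing $z$. By Proposition~\ref{curves}, this subset contains the generic point of a Hida curve. Proposition~\ref{normal}(ii) and \eqref{krull} now give $\dim Y\leq N+r-1$, which is absurd.
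\end{proof}

\begin{remark}\label{example}
Let $F=\Q$ and $n\geq3$, and let $E$ be an elliptic curve without complex multiplication. Let $p$ be a prime of good ordinary reduction, large enough in terms of $E$ and $n$. Take $\rho_x=\mathrm{Sym}^{n-1}V_pE$, and let $S$ contain the primes of bad reduction.

This point is classical by \cite{NT}. The hypotheses on the image of $\bar\rho$ follow from Serre's open image theorem (for adequacy, see the introduction of \cite{MT}). The restriction of $V_pE$ to $G_{\Q_p}$ is non-split \cite[IV, A.2.4]{Serre}. So the symmetric power of the Hida family through $E$, twisted to have constant determinant, is a non-degenerate Hida curve. Its points are $\epsilon^{n-1}$-polarized. The Selmer group in Theorem~\ref{selfdual} vanishes at $x$ by \cite{AC}.

All three theorems therefore apply. Every component of $X$ through $x$ has dimension at least $n(n-1)/2+m$, and its classical points are nowhere dense. Every classical family through the curve is essentially self-dual, of dimension at most $m(m+1)$. For $n=3$ these two numbers are $4$ and $2$. By Theorem~\ref{selfdual}, the bound of Theorem~\ref{bound} for pure families is attained for every $n\geq 3$.
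\end{remark}

\begin{remark}
Take $F$ imaginary quadratic and $n=3$, the setting of \cite{B}. Then $N+r=8$ and $r+\nu=5$. The second number is the dimension, twists being removed, of the space filled by Chenevier's infinite fern for $\mathrm U(3)$ \cite{Ch}. Under the hypotheses of Theorem~\ref{selfdual}, allowing all the cusp forms of $\GL_3$ over $F$ does not produce any classical family through the curve outside the unitary locus.
\end{remark}

\end{document}
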